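# A Multiscale Counting Bound for Cuts and its Application to the Random-Field Ising Model

Claude

*Autonomous unpublished manuscript*

## Abstract

We prove that the random-field Ising model has long-range order, at low temperature and weak disorder, on every bounded-degree graph that satisfies a $d$-dimensional isoperimetric inequality with $d>2$. This establishes the prediction of Imry and Ma with no assumption of symmetry, lattice structure or polynomial growth. The condition $d>2$ cannot be weakened to $d\ge 2$. As an application, we show that on a vertex-transitive graph the Gaussian model has an ordered phase if and only if simple random walk is transient.

The proof rests on a decomposition theorem and a counting bound for cuts, loosely analogous to those used to sparsify linear codes. On $\mathbb Z^d$ one counts the coarse-grainings of all contours around a vertex, but on general graphs the corresponding bound is false. We show that every cut around a vertex can be pruned to one drawn from a fixed family, and that this family obeys the lattice bound at every scale, up to a small loss in the exponents.

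## 1 Introduction

In this work we determine which isoperimetric dimensions guarantee that a ferromagnet stays ordered in a weak random magnetic field. We begin with the model and its history.

### 1.1 The Random-Field Ising Model

Let $G$ be an infinite connected graph with maximum degree $\Delta$. For a finite vertex set $U$, let $\partial U$ be the set of edges with exactly one endpoint in $U$, and write $b(U)=|\partial U|$.

**Definition 1.1.** $G$ satisfies a *$d$-dimensional isoperimetric inequality* with constant $c_0\in(0,1]$ if $b(U)\ge c_0|U|^{1-1/d}$ for every finite $U$.

A *random field* is a family $h=(h_x)$ of independent symmetric random variables with $\mathbb E e^{th_x}\le e^{t^2/2}$ for all real $t$. Standard Gaussians and uniform signs are examples.

**Definition 1.2.** For $\beta,\varepsilon>0$ and a finite vertex set $\Lambda$, the measure $\mu^+_{\Lambda,h}$ on configurations $\sigma\in\{\pm1\}^\Lambda$, extended by $+1$ outside $\Lambda$, is

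$$\mu^+_{\Lambda,h}(\sigma)=\frac1{Z(h)}\exp\Big(\beta\sum_{xy}\sigma_x\sigma_y+\beta\varepsilon\sum_{x\in\Lambda}h_x\sigma_x\Big).$$

The first sum is over edges meeting $\Lambda$. The measure $\mu^-_{\Lambda,h}$ is defined with $-1$ outside $\Lambda$.

By the FKG inequality, these measures converge monotonically to Gibbs measures $\mu_h^+$ and $\mu_h^-$ as $\Lambda$ grows. The Gibbs measure is unique exactly when $\mu^+_h=\mu^-_h$.

### 1.2 Motivation

Imry and Ma [IM75] observed that flipping a region $U$ costs about $b(U)$ in interaction energy, and typically gains about $\varepsilon|U|^{1/2}$ from the field. They predicted that order survives precisely in dimensions above two.

On $\mathbb Z^d$ this is a theorem. Following work of Chalker [Cha83] and of Fisher, Fröhlich and Spencer [FFS84], order for $d\ge3$ was proved by Imbrie [Imb85] at zero temperature and by Bricmont and Kupiainen [BK88] at low temperature. Aizenman and Wehr [AW90] proved uniqueness for $d\le2$. Ding and Zhuang [DZ24] found a short proof of order, which has been extended to all subcritical temperatures [DLX24] and to long-range interactions [ABM23, DHM24]. The model has also been analyzed on regular trees [BRZ98].

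The Imry–Ma argument mentions only isoperimetry, so one expects its conclusion on general graphs. Without a field, the corresponding question is that of Benjamini and Schramm [BS96], who asked whether dimension above one forces a percolation transition. This was proved above dimension four in [DGRSY20], above two in [EST25], and recently in full. See Hartarsky, Severo and Teixeira [HST26] for that development and for a weighted version.

These results do not control a random field, and the lattice method breaks down for a concrete reason. That method shows that, with high probability, every hole-free connected set around the origin has total field small compared with its boundary. Now glue a copy of $\mathbb Z^3$ to each vertex of a binary tree. This graph satisfies a 3-dimensional inequality. A path of length $\ell^2$ from the root, followed by a cube of side $\ell$, has boundary $O(\ell^2)$. There are $2^{\ell^2}$ disjoint cubes to choose from, so the best one carries a Gaussian field of order $\ell^{5/2}$. The lattice estimate thus fails for every $\varepsilon>0$.

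### 1.3 Main Results

**Theorem 1.3.** *Suppose $G$ satisfies a $d$-dimensional isoperimetric inequality with $d>2$. There are $\beta_0,\varepsilon_0,c>0$, depending only on $d,c_0,\Delta$, such that for all $\beta\ge\beta_0$, all $\varepsilon\le\varepsilon_0$, every finite $\Lambda$ and every $o\in\Lambda$,*

$$\Pr_h\big[\mu^+_{\Lambda,h}(\sigma_o=-1)>e^{-\beta/4}\big]\le e^{-c/\varepsilon^2}.$$

*Moreover, $\mu_h^+\ne\mu_h^-$ almost surely.*

By [AW90], the graph $\mathbb Z^2$ shows that $d=2$ does not suffice.

The theorem follows from a statement about cuts alone. Write $\oplus$ for symmetric difference, and set

$$a=1/d,\qquad \gamma=(1-2a)/10.$$

A *scale* is a number $S\in\{1,2,4,\dots\}$.

**Theorem 1.4.** *Let $G$ be as above. There is $C=C(d,c_0,\Delta)$ such that for every finite $\Lambda$ and $o\in\Lambda$, there are families $\mathcal A_1,\mathcal A_2,\dots$ of subsets of $\Lambda$ with the following properties.*

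1. *(Decomposition.) For every $M\subseteq\Lambda$ containing $o$, there are $n\ge1$ and $A\in\mathcal A_n$ with $b(M\oplus A)\le b(M)-2n/5$.*
2. *(Counting.) For every $n$ and every scale $S$, there is a family $\mathcal N_{n,S}$ of at most $\exp(CnS^{a-1+4\gamma})$ subsets of $\Lambda$ such that each $A\in\mathcal A_n$ differs from some member in at most $CnS^{a+\gamma}$ vertices. Furthermore $\mathcal N_{n,1}=\mathcal A_n$, and $\mathcal N_{n,S}=\{\emptyset\}$ when $S^{1-a}>n$.*

Apart from the terms in $\gamma$, these are the exponents obtained by rounding a contour of $\mathbb Z^d$ to cubes of volume $S$.

### 1.4 Applications

**Theorem 1.5.** *Let $G$ be infinite, connected, locally finite and vertex-transitive, and let the field be standard Gaussian.*

1. *If $G$ is transient, then $\mu_h^+\neq\mu_h^-$ almost surely for all large $\beta$ and small $\varepsilon$.*
2. *If $G$ is recurrent, then $\mu_h^+=\mu_h^-$ almost surely for all $\beta,\varepsilon>0$.*

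To our knowledge, part 1 is new even for amenable groups of superpolynomial growth, such as the lamplighter and Grigorchuk groups. Part 2 is the Aizenman–Wehr argument, included to complete the dichotomy.

### 1.5 Proof Techniques

Our proof shares its emphasis on counting bounds with the code sparsification of Khanna, Putterman and Sudan [KPS24]. Karger's cut-counting bound [Kar93] fails for general linear codes. They recover it by first separating out the dense obstructions, then use it to discard most coordinates, and recurse over scales. We take loosely analogous steps for the binary code of cuts, although we do not invoke their theorem.

First, we write a cut as a sum over $\mathbb F_2$ of well-connected pieces. We keep the pieces near $o$, stopping as soon as their total boundary ceases to grow geometrically. This removes long thin connections like the one in the example above. The two steps adapt expander decomposition [KVV04] and region growing [LR99].

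Second, we show that a family of cuts whose differences lie in a known region is approximately determined by one coordinate out of every $S$. This is a packing argument in the style of Haussler [Hau95]. It uses a spreading-metric estimate related to [ENRS00] and the greedy clustering of [STA97].

Third, we contract dense sets of bounded size. In the contracted graph, the error of a coarse approximation to a piece can be located with few bits. This supplies the known region for the next finer scale, and gives a recursion.

The passage from Theorem 1.4 to Theorem 1.3 uses the sign-flip argument of [DZ24] and chaining as in [FFS84].

### 1.6 Organization

In §2 we prove the decomposition part of Theorem 1.4. In §3 we prove the puncturing lemma, and in §4 we use it to obtain the counting part. Theorems 1.3 and 1.5 are proved in §5 and §6.

## 2 A Decomposition Theorem for Cuts

### 2.1 Preliminaries

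Fix $G,\Lambda,o$ as in Theorem 1.4. Unless stated otherwise, sets are subsets of $\Lambda$ and boundaries are taken in $G$. Implied constants depend only on $d,c_0,\Delta$.

Every nonempty set has $b(U)\ge1$. Since $\partial(U\oplus W)=\partial U\oplus\partial W$, we have

$$b(U\oplus W)=b(U)-b(W)+2|\partial W\setminus\partial U|.\tag{1}$$

Isoperimetry gives $|U|\le(b(U)/c_0)^{1/(1-a)}$. In particular,

$$b(U)\le(2S)^{1-a}\quad\Longrightarrow\quad|U|=O(S^a\,b(U)).\tag{2}$$

Let $c_1=(2-2^{1-\gamma})/20$.

**Definition 2.1.** A nonempty set $Q$ is *linked* if for every set $D$,

$$|\partial D\setminus\partial Q|\ge c_1\min\{b(D),\,b(Q\oplus D)\}^{1-\gamma}.$$

**Definition 2.2.** An *$n$-forest* is a finite list of linked sets $Q_i$, called *pieces*, with $\sum_i b(Q_i)=n$. Each piece has an *anchor* $v_i\in Q_i$ and a *depth* in $\{0,\dots,T\}$, for some $T$, subject to three conditions.

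1. Every piece of depth $0$ has anchor $o$.
2. Every piece $Q_i$ of depth $t>0$ has a *parent* $Q_j$ of depth $t-1$, and $v_i$ is an endpoint of an edge of $\partial Q_j$.
3. At most $(5/6)^{T-t}n$ pieces have depth $t$.

We let $\mathcal A_n$ be the family of all sums $\bigoplus_iQ_i$ of $n$-forests.

### 2.2 The Pruning Algorithm

Let $w(m)=m-m^{1-\gamma}/10$. Then $0.9m\le w(m)\le m$ for all integers $m\ge0$.

> **Algorithm 1: Prune$(M)$**
>
> 1. Write $M=Q_1\oplus\dots\oplus Q_r$ with nonempty sets $Q_i$ minimizing $\sum_iw(b(Q_i))$.
> 2. Let $J_0=\{i:o\in Q_i\}$. Obtain $J_{t+1}$ from $J_t$ by adding every $i$ such that $\partial Q_i\cap\partial Q_j\neq\emptyset$ for some $j\in J_t$.
> 3. Let $A_t=\bigoplus_{i\in J_t}Q_i$. Return $A_T$ for the least $T$ with $|\partial A_T\setminus\partial M|\le b(A_T)/4$.

The minimum in line 1 exists because $\Lambda$ is finite and each term is at least $0.9$.

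**Claim 2.3.** *Each $Q_i$ is linked. Moreover, every index set $J$ satisfies $b(\bigoplus_{i\in J}Q_i)\ge0.9\sum_{i\in J}b(Q_i)$.*

*Proof.* Let $Q=Q_i$, fix $D$, and put $x=b(D)$ and $y=b(Q\oplus D)$. Replacing $Q$ by $D$ and $Q\oplus D$, omitting empty sets, cannot lower the objective. Hence $w(x)+w(y)\ge w(b(Q))$. Using (1) and $b(Q)\le x+y$,

$$2|\partial D\setminus\partial Q|=x+y-b(Q)\ge\frac{x^{1-\gamma}+y^{1-\gamma}-(x+y)^{1-\gamma}}{10}.$$

The numerator is nondecreasing in each of $x$ and $y$. It is therefore at least $(2-2^{1-\gamma})\min\{x,y\}^{1-\gamma}$, so $Q$ is linked.

Replacing the sets indexed by $J$ by their sum $A$ cannot lower the objective either. So $0.9\sum_{i\in J}b(Q_i)\le w(b(A))\le b(A)$. ∎

*Proof of Theorem 1.4(1).* Run Algorithm 1, and let $N_t=\sum_{i\in J_t}b(Q_i)$. Since $o\in M$, the set $J_0$ is nonempty and $N_0\ge1$.

An edge of $\partial A_t\setminus\partial M$ lies in an odd number of the boundaries indexed by $J_t$, but in an even number of all the $\partial Q_i$. It therefore lies in $\partial Q_i$ for some $i\in J_{t+1}\setminus J_t$. This gives

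$$|\partial A_t\setminus\partial M|\le N_{t+1}-N_t.$$

The sets $J_t$ eventually stabilize, so $T$ exists. For $t<T$, Claim 2.3 gives $N_{t+1}-N_t>b(A_t)/4\ge N_t/5$. Thus $N_t\le(5/6)^{T-t}n$, where $n=N_T$.

For $i\in J_T$, let the depth of $Q_i$ be the least $t$ with $i\in J_t$. Pieces of depth $0$ get anchor $o$. A piece of depth $t>0$ shares a boundary edge with a piece of depth $t-1$. Take that piece as its parent, and the endpoint of the edge in $Q_i$ as its anchor. At most $N_t$ pieces have depth $t$, so this is an $n$-forest and $A_T\in\mathcal A_n$.

Finally, (1), the stopping rule and Claim 2.3 give

$$b(M\oplus A_T)\le b(M)-b(A_T)/2\le b(M)-2n/5.\qquad∎$$

## 3 Puncturing a Family of Cuts

We write $\binom N{\le k}=\sum_{i\le k}\binom Ni$, which is at most $(eN/k)^k$ for $1\le k\le N$.

**Lemma 3.1.** *Let $\Omega$ be a finite vertex set in a locally finite graph, and let $S\ge1$ be an integer. Suppose that $|U|\le\lambda b(U)$ for all $U\subseteq\Omega$ with $|U|\le S$. Let $U_0,L\subseteq\Omega$, and let $\mathcal F$ be a family of subsets of $\Omega$, each satisfying*

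$$b(U)\le n,\qquad U\oplus U_0\subseteq L,\qquad|U\oplus U_0|\le kS.$$

*Then there is $\mathcal F'\subseteq\mathcal F$ of size at most $2\binom{|L|}{\le4k}$ such that every member of $\mathcal F$ differs from some member of $\mathcal F'$ in at most $288\lambda n\log_2(4S)$ vertices.*

Put $q=\log_2(4S)$. We may assume $\mathcal F\ne\emptyset$. Let $\mathcal F'$ be a maximal subfamily whose members pairwise differ in more than $288\lambda nq$ vertices. By maximality, only its size needs to be bounded.

Draw $U$ uniformly from $\mathcal F'$. For vertices $x,y$ of the graph, define

$$\delta(x,y)=\Pr[\mathbf 1_U(x)\ne\mathbf 1_U(y)],\qquad\pi(x)=\Pr[x\in U].$$

Then $\delta$ is a pseudometric, and its sum over all edges is $\mathbb E\,b(U)\le n$.

Let $r(x)$ be the minimum of $\pi(x)$ and the distance from $x$ to its $S$-th nearest point of $\Omega$. Here a point of $\Omega$ counts as its own nearest point, and the distance is infinite if $|\Omega|<S$. The function $r$ is 1-Lipschitz for $\delta$ and vanishes outside $\Omega$. Fewer than $S$ points of $\Omega$ are at distance less than $r(x)$ from $x$.

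**Claim 3.2.** $\sum_xr(x)\le12\lambda nq$.

*Proof.* For $z\in\Omega$, let $g_z(x)=\max\{0,\,r(x)/2-\delta(z,x)\}$. This function is $3/2$-Lipschitz. If $g_z(x)>0$, then $x\in\Omega$ and $\delta(z,x)<r(x)$. Also $r(z)\ge r(x)-\delta(z,x)>\delta(z,x)$. So each function $g_z$, and each vector $g(x)=(g_z(x))_{z\in\Omega}$, has support of size at most $S$. It follows that

$$\|g(x)-g(y)\|_q\le\tfrac32(2S)^{1/q}\delta(x,y)\le3\delta(x,y).$$

On nonnegative vectors, define $\Phi(g)_z=g_z^q/\|g\|_q^{q-1}$, with $\Phi(0)=0$. By Hölder's inequality, its derivative at $g\ne0$ in direction $\xi$ has $\ell_1$ norm at most $q\|\xi\|_q+(q-1)\|\xi\|_q$. So $\Phi$ is $2q$-Lipschitz from $\ell_q$ to $\ell_1$.

Set $f_z(x)=\Phi(g(x))_z$. Then

$$\sum_zf_z(x)=\|g(x)\|_q\ge r(x)/2,\qquad\sum_z|f_z(x)-f_z(y)|\le6q\,\delta(x,y).$$

Each $f_z$ is supported on at most $S$ points of $\Omega$. Applying the hypothesis to its level sets and integrating gives

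$$\sum_xf_z(x)\le\lambda\sum_{\text{edges }xy}|f_z(x)-f_z(y)|.$$

Summing over $z$ yields $\sum_xr(x)/2\le6q\lambda n$. ∎

*Proof of Lemma 3.1.* For each $x\in\Omega$ with $r(x)<\pi(x)$, let $N_x$ consist of $S$ points of $\Omega$ within distance $r(x)$ of $x$. Scan these $x$ in increasing order of $r(x)$. Declare $x$ a *center* if $N_x$ is disjoint from $N_z$ for all earlier centers $z$.

Each scanned $x$ then has a center $z(x)$, possibly itself, with $r(z(x))\le r(x)$ and $N_{z(x)}\cap N_x\ne\emptyset$. All of $N_{z(x)}$ lies within distance $3r(x)$ of $x$.

Choose a uniformly random representative from $N_z$ for each center $z$, and let $P$ be the set of representatives. The sets $N_z$ are disjoint, so each vertex is chosen with probability at most $1/S$. We can therefore fix $P$ so that the average of $|(U\oplus U_0)\cap P|$ over $U\in\mathcal F'$ is at most $k$.

We now reconstruct $U$ from $U\cap P$. Include a scanned vertex $x$ exactly when the representative of $z(x)$ is in $U$. Exclude every other $x$; for these, $\pi(x)=r(x)$. Each vertex is misclassified with probability at most $3r(x)$. By Claim 3.2, the average number of errors is at most $36\lambda nq$.

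By Markov's inequality, at least half of the members of $\mathcal F'$ have at most $144\lambda nq$ errors and also satisfy $|(U\oplus U_0)\cap P|\le4k$. Two such members that agree on $P$ differ in at most $288\lambda nq$ vertices, so they are equal. Each is thus determined by $(U\oplus U_0)\cap P$, a subset of $L$ of size at most $4k$. ∎

## 4 A Counting Bound at Every Scale

Lemma 3.1 needs a region $L$ containing the error of the previous approximation. We first show that such a region has a short description.

### 4.1 Contracting the Dense Parts

Fix a scale $S$ and let $m=\lceil(2\Delta S/c_0)^2\rceil$. Then $m\ge S$, and every set with $b(U)\le2\Delta S$ has $|U|\le m$.

Among partitions of $\Lambda$ into parts of size at most $m$, fix one that maximizes the number of edges inside parts. For a set $Y$, let $X(Y)$ count the edges that have both endpoints in $Y$ but in different parts.

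**Claim 4.1.** *If $|Y|\le m$, then $X(Y)\le b(Y)$.*

*Proof.* Remove the vertices of $Y$ from their parts and make $Y$ a new part. This gains $X(Y)$ internal edges and loses at most $b(Y)$. ∎

Let $\Gamma$ be the graph on $\Lambda$ in which two vertices are adjacent if they are adjacent in $G$ or lie in the same part. All distances in this section are measured in $\Gamma$. A ball of radius $r$ has at most $(m+\Delta)^r$ vertices.

**Lemma 4.2.** *There is an integer $\rho=O(S^{2\gamma})$ such that the following hold for every linked set $Q$.*

1. *If $|Q|\le m$, then any two vertices of $Q$ are within distance $\rho$.*
2. *Let $v\in Q$, let $Q'$ be any set, and let $E=Q\oplus Q'$. Let $R$ consist of $v$ and all vertices of $\Lambda$ incident to $\partial Q'$. Then for each $x\in E$, the ball of radius $\rho$ around $x$ meets $R$ or contains at least $S$ vertices of $E$.*

*Proof.* Fix $Q'$ and $x\in E=Q\oplus Q'$. Let $Y_0$ be the intersection of $E$ with the part containing $x$. Obtain $Y_{t+1}$ from $Y_t$ by adding, for each $G$-neighbor $y\in E$ of $Y_t$, the intersection of $E$ with the part containing $y$. Every vertex of $Y_t$ is within distance $2t+1$ of $x$.

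Call stage $t$ *regular* if all of the following hold:

- $|Y_t|\le m$;
- no vertex of $Y_t$ is incident to $\partial Q'$;
- $b(Y_t)\le b(Q\oplus Y_t)$.

At a regular stage, an edge from $Y_t$ to the complement of $E$ lies in $\partial E=\partial Q\oplus\partial Q'$, and hence in $\partial Q$. So every edge of $\partial Y_t\setminus\partial Q$ joins $Y_t$ to $E\setminus Y_t$. Such an edge joins different parts, and it is counted by $X(Y_{t+1})$ but not by $X(Y_t)$. Since $Q$ is linked, Claim 4.1 gives

$$X(Y_{t+1})-X(Y_t)\ge c_1b(Y_t)^{1-\gamma}\ge c_1\max\{1,X(Y_t)\}^{1-\gamma}.$$

The sequence $X(Y_t)$ is nondecreasing, and it is at most $\Delta m$ at regular stages. At most one regular stage has $X(Y_t)=0$, and at most $1+2^{j\gamma}/c_1$ have $2^j\le X(Y_t)<2^{j+1}$. Hence some stage $t\le t_0$ is not regular, where $t_0=O(m^\gamma)=O(S^{2\gamma})$ is an integer. Set $\rho=6t_0+4$.

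For part 1, take $Q'=\emptyset$. The first two conditions always hold, so some $t\le t_0$ has $b(Y_t)>b(Q\setminus Y_t)$. The edges between $Y_t$ and $Q\setminus Y_t$ count on both sides. Therefore $Y_t$ contains the inner endpoints of more than half of the edges of $\partial Q$. The sets obtained from any two starting vertices must intersect, so those vertices are within distance $4t_0+2$.

For part 2, take a non-regular stage $t\le t_0$. We are done if $|Y_t|\ge S$ or if $Y_t$ meets $R$. Otherwise,

$$b(Q\oplus Y_t)<b(Y_t)<\Delta S.$$

Then $b(Q)<2\Delta S$, so $|Q|\le m$. The first inequality also forces $\partial Y_t$ and $\partial Q$ to share an edge. By the bound proved in part 1, the distance from $x$ to $v$ is at most $(2t_0+1)+1+(4t_0+2)=\rho$. ∎

Let $H=(m+\Delta)^{2\rho+1}$, so that $\log H=O(S^{3\gamma})$. Say that a set $W$ is *attached* to a set $R$ if $W$ can be ordered so that each element is within distance $2\rho+1$ of $R$ or of an earlier element.

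**Claim 4.3.** *For $k\ge1$, at most $(e(|R|+k)H/k)^k$ sets of size at most $k$ are attached to a given $R$. The same holds in a disjoint union of copies of $\Gamma$.*

*Proof.* Fix an order on the vertices. Repeatedly take the first unqueried vertex within distance $2\rho+1$ of $R$ or of an element of $W$ found so far, and query whether it belongs to $W$. This finds all of $W$. There are at most $(|R|+k)H$ queries, at most $k$ answers are positive, and the answers determine $W$. ∎

**Claim 4.4.** *In the setting of Lemma 4.2(2), there is a set $W$ attached to $R$ such that $|W|\le|E|/S$ and every vertex of $E$ is within distance $2\rho$ of $R\cup W$.*

*Proof.* We first show that every component $D$ of $G[E]$ meets $R$. If $D$ has no vertex incident to $\partial Q'$, then $\partial D\subseteq\partial Q$. Since $Q$ is linked and $D\neq\emptyset$, this forces $D=Q$, which contains $v$.

Start with $W=\emptyset$. Suppose some vertex of $E$ is farther than $2\rho$ from $R\cup W$. By the previous paragraph, some such vertex has a $G$-neighbor within distance $2\rho$ of $R\cup W$. Add that vertex to $W$ and repeat. The final set is attached to $R$.

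The balls of radius $\rho$ around the points of $W$ are disjoint and avoid $R$. By Lemma 4.2(2), each contains at least $S$ vertices of $E$. ∎

### 4.2 The Recursion

Fix $n$. Choose a constant $K$ such that $288c_0^{-1}S^a\log_2(4S)\le KS^{a+\gamma}$ for all $S\ge1$. A piece $Q$ is *visible at scale $S$* if $b(Q)\ge S^{1-a}$.

**Definition 4.5.** An *$S$-sketch* of an $n$-forest is a sequence $(v_1,Q_1'),\dots,(v_p,Q_p')$ such that, for some enumeration $Q_1,\dots,Q_p$ of the pieces visible at scale $S$, the vertex $v_j$ is the anchor of $Q_j$ and

$$\sum_jb(Q_j')\le n,\qquad\sum_j|Q_j\oplus Q_j'|\le KnS^{a+\gamma}.$$

When $S=1$, we require in addition that $Q'_j=Q_j$ for all $j$.

**Lemma 4.6.** *For each scale $S$, there is a collection $\mathcal S_S$ of sequences that contains an $S$-sketch of every $n$-forest and satisfies $\log|\mathcal S_S|=O(nS^{a-1+4\gamma})$.*

*Proof.* If $S^{1-a}>n$, no piece is visible, and we let $\mathcal S_S$ contain only the empty sequence. We proceed downward through the remaining scales. Suppose that $S^{1-a}\le n$ and that $\mathcal S_{2S}$ has been constructed. Put

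$$u=nS^{a+\gamma-1}\ge1.$$

For each forest, fix a $2S$-sketch in $\mathcal S_{2S}$ and an enumeration witnessing it. Call a piece *old* if it is visible at scale $2S$, and *new* if it is visible at scale $S$ but is not old. There are at most $nS^{a-1}\le u$ old and new pieces in total.

We record further data about the forest, and count the possibilities for a given $2S$-sketch. The objects $\Gamma,\rho,H$ are those of scale $S$.

*Step 1: locating the errors of old pieces.* For each old piece $Q_j$, let $E_j=Q_j\oplus Q_j'$. Let $R_j$ consist of $v_j$ and the vertices of $\Lambda$ incident to $\partial Q'_j$. The sketch determines the sets $R_j$, and

$$\sum_j|R_j|\le u+2n=O(uS),\qquad\sum_j|E_j|=O(uS).$$

Record the sets $W_j$ given by Claim 4.4. Their total size is $O(u)$. Apply Claim 4.3 with one copy of $\Gamma$ for each $j$, taking $k$ to be a suitable constant times $u$. The number of possibilities for $(W_j)_j$ is at most

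$$(2SH)^{O(u)}=\exp(O(uS^{3\gamma})).$$

Let $L_j$ be the set of vertices within distance $2\rho$ of $R_j\cup W_j$. It is determined by the recorded data and contains $E_j\cup R_j$. Also $\sum_j|L_j|=O(uSH)$.

*Step 2: locating the new pieces.* Let $\mathcal T$ consist of the new pieces and all their ancestors that are not old. At each depth, $\mathcal T$ has at most as many members as there are new pieces. By condition 3 of Definition 2.2,

$$|\mathcal T|\le\sum_{i\ge0}\min\{nS^{a-1},(5/6)^in\}=O(nS^{a-1}\log(2S))=O(u).$$

Every piece in $\mathcal T$ has boundary less than $2S$, and hence size at most $m$. By Lemma 4.2(1), it lies within distance $\rho$ of its anchor.

We claim that the set of anchors of $\mathcal T$ is attached to $\{o\}\cup\bigcup_jL_j$. List the pieces of $\mathcal T$ by depth, and consider one with anchor $v$.

- If it has depth $0$, then $v=o$.
- If its parent is not old, then the parent is in $\mathcal T$, and $v$ is within distance $\rho+1$ of the parent's anchor.
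- If its parent is an old piece $Q_j$, then $v$ is incident to $\partial Q_j\subseteq\partial Q_j'\cup\partial E_j$. So $v$ is within distance $1$ of $L_j$.

Record this set of anchors. By Claim 4.3, there are $(2SH)^{O(u)}=\exp(O(uS^{3\gamma}))$ possibilities. Record also the number of new pieces anchored at each of its points, for which there are $2^{O(u)}$ possibilities.

Number the new pieces after the old ones, sorting them by anchor in a fixed order of $\Lambda$. The recorded data now determine the total number $p$ of old and new pieces, and the sequence $v_1,\dots,v_p$. For a new piece $Q_j$, set $Q_j'=\emptyset$ and $E_j=Q_j$, and let $L_j$ be the ball of radius $\rho$ around $v_j$. Using (2) for the new pieces, we have

$$E_j\subseteq L_j\ \text{ for all }j,\qquad\sum_{j\le p}|E_j|=O(uS),\qquad\sum_{j\le p}|L_j|=O(uSH).$$

*Step 3: puncturing.* Fix the $2S$-sketch and all recorded data. Work in $p$ disjoint copies of $G$, with $\Omega=\Lambda\times[p]$. A set $U\subseteq\Omega$ with $|U|\le S$ satisfies $|U|\le c_0^{-1}S^ab(U)$, by isoperimetry in each copy. Put

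$$U_0=\bigcup_jQ_j'\times\{j\},\qquad L=\bigcup_jL_j\times\{j\}.$$

Let $\mathcal F$ be the family of sets $\bigcup_{j\le p}Q_j\times\{j\}$ arising from forests with this sketch and these data. Lemma 3.1 applies with $\lambda=c_0^{-1}S^a$ and $k=O(u)$. It gives a subfamily $\mathcal F'$ of size $\exp(O(uS^{3\gamma}))$ that approximates every member of $\mathcal F$ to within $KnS^{a+\gamma}$ vertices.

If $S=1$, we take $\mathcal F'=\mathcal F$ instead. Its size is at most $\binom{|L|}{\le O(u)}=\exp(O(u))$.

Split each member of $\mathcal F'$ into its $p$ copies, pair these with $v_1,\dots,v_p$, and put the resulting sequence in $\mathcal S_S$. Members of $\mathcal F'$ have boundary at most $n$, so every forest now has an $S$-sketch in $\mathcal S_S$. The three steps give

$$\log|\mathcal S_S|\le\log|\mathcal S_{2S}|+O(nS^{a-1+4\gamma}),$$

with an implied constant independent of $S$ and $n$. Since $a-1+4\gamma<0$, summing over the scales $S,2S,4S,\dots$ proves the lemma. ∎

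*Proof of Theorem 1.4(2).* For $S\ge2$, let $\mathcal N_{n,S}$ consist of the sums $\bigoplus_jQ_j'$ of the sequences in $\mathcal S_S$. By (2), the invisible pieces of a forest have total size $O(nS^a)$. So the sum of a forest differs from the sum of its sketch in $O(nS^{a+\gamma})$ vertices. If $S^{1-a}>n$, then $\mathcal N_{n,S}=\{\emptyset\}$ by construction.

At $S=1$, every piece is visible and sketches are exact. Hence $|\mathcal A_n|\le|\mathcal S_1|\le e^{O(n)}$, and we may take $\mathcal N_{n,1}=\mathcal A_n$. ∎

## 5 Application to the Random-Field Ising Model

For $A\subseteq\Lambda$, let $h^A$ and $\sigma^A$ be obtained from $h$ and $\sigma$ by reversing signs on $A$. Following [DZ24], define

$$D_A=\beta^{-1}\log\frac{Z(h^A)}{Z(h)}.$$

The next claim is their increment bound. We prove it for subgaussian fields by the martingale argument of [Kon14].

**Claim 5.1.** *For distinct $A,B\subseteq\Lambda$ and $y>0$,*

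$$\Pr[D_A-D_B>y]\le\exp\Big(-\frac{y^2}{16\varepsilon^2|A\oplus B|}\Big).$$

*Proof.* Condition on the field outside $A\oplus B$. Reversing all remaining signs exchanges $h^A$ and $h^B$. So $D_A-D_B$ has conditional mean zero.

Changing one field value by $s$ changes $D_A-D_B$ by at most $2\varepsilon|s|$. Reveal the remaining values one at a time, and let $\xi$ be the martingale increment at $x$. Let $h_x'$ be an independent copy of $h_x$. Jensen's inequality and symmetrization give

$$\mathbb E[e^{t\xi}\mid\text{past}]\le\mathbb E\cosh\big(2\varepsilon t(h_x-h_x')\big)\le e^{4\varepsilon^2t^2}.$$

Multiply these bounds and apply Markov's inequality with $t=y/(8\varepsilon^2|A\oplus B|)$. ∎

**Lemma 5.2.** *For all sufficiently small $\varepsilon$, with probability at least $1-e^{-c/\varepsilon^2}$ we have $D_A\le3n/10$ for all $n$ and all $A\in\mathcal A_n$.*

*Proof.* Choose $\theta>0$ so that $\sum_S\theta S^{-\gamma}=3/10$, where the sum is over all scales. Fix $n$ and a scale $S$ with $S^{1-a}\le n$. Consider the pairs $(U,U')\in\mathcal N_{n,S}\times\mathcal N_{n,2S}$ with $|U\oplus U'|\le3CnS^{a+\gamma}$.

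Since $a-1+4\gamma=-a-6\gamma$, there are at most $\exp(2CnS^{-a-6\gamma})$ such pairs. By Claim 5.1, each satisfies

$$\Pr[D_U-D_{U'}>\theta nS^{-\gamma}]\le\exp\Big(-\frac{\theta^2nS^{-a-3\gamma}}{48C\varepsilon^2}\Big).$$

For small $\varepsilon$, the probability that this event occurs for some pair is at most $\exp(-c'nS^{-a-3\gamma}/\varepsilon^2)$, for a constant $c'>0$.

The bound $S^{1-a}\le n$ gives $nS^{-a-3\gamma}\ge n^{7\gamma/(1-a)}\ge n^{7\gamma}$. It also leaves at most $1+2\log_2n$ scales. So the total probability of all these events is at most

$$\sum_{n\ge1}(1+2\log_2n)\exp(-c'n^{7\gamma}/\varepsilon^2)\le e^{-c/\varepsilon^2}.$$

Suppose none of them occurs, and let $A\in\mathcal A_n$. Choose approximations $A_S\in\mathcal N_{n,S}$ as in Theorem 1.4, with $A_1=A$. Then $|A_S\oplus A_{2S}|\le3CnS^{a+\gamma}$, and $A_S=\emptyset$ once $S^{1-a}>n$. Since $D_\emptyset=0$,

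$$D_A=\sum_{S:\,S^{1-a}\le n}(D_{A_S}-D_{A_{2S}})\le3n/10.\qquad∎$$

*Proof of Theorem 1.3.* Let $M(\sigma)$ be the set of minus spins. Up to an additive constant, $\sum_{xy}\sigma_x\sigma_y$ equals $-2b(M(\sigma))$. For $A\in\mathcal A_n$, let $\mathcal E_{n,A}$ be the set of configurations with

$$b(M(\sigma)\oplus A)\le b(M(\sigma))-2n/5.$$

Replacing $(\sigma,h)$ by $(\sigma^A,h^A)$ preserves the field term. For $\sigma\in\mathcal E_{n,A}$, it raises the interaction term by at least $4n/5$. The map $\sigma\mapsto\sigma^A$ is injective, so

$$\mu^+_{\Lambda,h}(\mathcal E_{n,A})\le e^{-4\beta n/5}\frac{Z(h^A)}{Z(h)}=e^{-4\beta n/5+\beta D_A}.$$

By Theorem 1.4(1), every $\sigma$ with $\sigma_o=-1$ belongs to some $\mathcal E_{n,A}$. On the event of Lemma 5.2, and for large $\beta$,

$$\mu^+_{\Lambda,h}(\sigma_o=-1)\le\sum_{n\ge1}e^{Cn-\beta n/2}\le e^{-\beta/4}.$$

For the last assertion, adjust $\beta_0$ and $\varepsilon_0$ so that the mean of $\sigma_o$ under $\mu^+_{\Lambda,h}$, averaged over $h$, is at least $1/2$ for every $\Lambda$. This bound passes to $\mu_h^+$. By symmetry, the corresponding average under $\mu_h^-$ is at most $-1/2$. So the Gibbs measure is non-unique with positive probability.

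Changing finitely many field values reweights the Gibbs measures bijectively. Non-uniqueness is therefore a tail event, and it has probability one. ∎

## 6 Application to Transitive Graphs

We use the following consequence of theorems of Gromov, Trofimov, Varopoulos, and Coulhon and Saloff-Coste. See [Woe00, §5].

**Fact 6.1.** *Let $G$ be infinite, connected, locally finite and vertex-transitive. If $G$ is transient, it satisfies a 3-dimensional isoperimetric inequality. If $G$ is recurrent, its balls satisfy $|B_r|=\Theta(r^D)$ for some $D\in\{1,2\}$.*

*Proof of Theorem 1.5.* Part 1 follows from Fact 6.1 and Theorem 1.3. For part 2 we follow [AW90], in a form close to [AP19].

For every integer $\ell\ge1$, some $r\in[\ell,2\ell)$ has $b(B_r)\le\Delta|B_{2\ell}|/\ell=O(\ell^{D-1})$. So there are arbitrarily large sets $\Lambda$ with $b(\Lambda)\le C'|\Lambda|^{1/2}$, where $C'$ depends only on $G$.

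Let $\phi_x(h)\in[0,2]$ be the difference between the means of $\sigma_x$ under $\mu_h^+$ and $\mu_h^-$. By transitivity, $\phi=\mathbb E\phi_x$ does not depend on $x$. Suppose that $\phi>0$.

Each $\phi_x$ is the limit of its finite-volume versions on balls around $x$. By transitivity, the convergence in $L^1$ is uniform in $x$. For a fixed radius, these versions have finite range of dependence. Chebyshev's inequality therefore shows that $|\Lambda|^{-1}\sum_{x\in\Lambda}\phi_x\to\phi$ in probability as $|\Lambda|\to\infty$.

Let $F^\pm(h)$ be $\beta^{-1}$ times the logarithm of the partition function in $\Lambda$ with boundary spins $\pm1$. Then $|F^+-F^-|\le2b(\Lambda)$. By FKG monotonicity,

$$\frac{d}{dt}(F^+-F^-)(h+t\mathbf 1_\Lambda)\ge\varepsilon\sum_{x\in\Lambda}\phi_x(h+t\mathbf 1_\Lambda).$$

Fix $\kappa>0$ and put $\tau=\kappa|\Lambda|^{-1/2}$. Integrating gives

$$\varepsilon\int_0^\tau\sum_{x\in\Lambda}\phi_x(h+t\mathbf 1_\Lambda)\,dt\le4b(\Lambda)\le4C'|\Lambda|^{1/2}.\tag{3}$$

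For $0\le t\le\tau$, the law of $h+t\mathbf 1_\Lambda$ has a density with respect to the law of $h$, with second moment at most $e^{\kappa^2}$. By Cauchy–Schwarz, the integrand in (3) exceeds $\phi|\Lambda|/2$ with probability $1-o(1)$, uniformly in $t$.

Taking expectations in (3) and letting $|\Lambda|\to\infty$ gives $\varepsilon\kappa\phi/2\le4C'$. This fails for large $\kappa$, so $\phi=0$. Almost surely, then, $\mu_h^+$ and $\mu_h^-$ have the same one-site marginals. Since one stochastically dominates the other, they are equal. ∎

## 7 Conclusions

We showed that isoperimetric dimension above two forces long-range order in the random-field Ising model on bounded-degree graphs. For Gaussian fields on transitive graphs, an ordered phase exists exactly in the transient case.

Our argument loses a small power of the scale, so it does not cover profiles such as $b(U)\ge|U|^{1/2}(\log|U|)^C$. It would be interesting to find the exact integral condition on the profile. We also leave open the extension to unbounded degrees and to the random-field Potts model.
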